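# Spectral decomposition and asymptotic completeness for dissipative $N$-body Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$-body Schrödinger operators $H=K-iW$. The potentials have a short-range absorptive part of arbitrary strength, and their real part may be long-range, Coulomb forces included. We prove that every solution of the Schrödinger equation is asymptotic to a superposition of freely moving stable clusters. No assumption is made on eigenvalues, thresholds or spectral singularities. We deduce that the absolutely continuous spectral subspace of $H$ is the closed span of the ranges of the channel wave operators, and obtain a spectral decomposition of the Hilbert space. If the imaginary parts have no sign, the same asymptotics holds for every solution with finite total gain. An example shows that completeness can fail when the absorption decays like $|x|^{-\sigma}$, for any $\sigma<1$. The results apply to the many-body nuclear optical model and to Lindblad equations with particle loss.

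## 1. Introduction

This paper concerns the large-time behavior of the equation
$$i\partial_tu=Hu,\qquad H=-\sum_{j=1}^N\frac{\Delta_j}{2m_j}+\sum_{j<k}V_{jk}(x_j-x_k),\tag{1.1}$$
with complex potentials $V_{jk}$.

Potentials with negative imaginary part describe absorption in the optical model of Feshbach, Porter and Weisskopf [9]. As soon as the projectile is composite, for instance a deuteron which can break up, the model has $N\ge3$. It then has several channels and, in general, Coulomb forces. One expects that whatever is not absorbed eventually separates into stable fragments.

For $N=2$ and short-range potentials, such results go back to Davies [1, 2] and Simon [17]. Faupin and Fröhlich [8] related the closedness of the range of the wave operator to the absence of spectral singularities. Faupin and Frantz [7] obtained a decomposition into bound, absolutely continuous and asymptotically disappearing states, also for non-dissipative operators, and Frantz [10] developed the corresponding scattering theory. The main results of [7, 8, 10] require a relatively compact perturbation, finitely many eigenvalues, and finitely many spectral singularities of finite order. Relative compactness fails for $N\ge3$, where the essential spectrum need not even be real. Kato's weak coupling method [14] was carried over to $N$ bodies by Iorio and O'Carroll [13], but it is a one-channel theory.

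For real potentials, $N$-body asymptotic completeness is the theorem of Sigal and Soffer [16]. Other proofs were given by Graf [12], Yafaev [20] and, recently, Skibsted [18]. Dereziński [4] treated long-range potentials decaying like $|x|^{-\mu}$ with $\mu>\sqrt3-1$. These proofs use the unitarity of the dynamics and the functional calculus of $H$.

We prove asymptotic completeness for (1.1), for every $N$, when $\operatorname{Im}V_{jk}\le0$ is short-range and $\operatorname{Re}V_{jk}$ has a long-range part with $\mu>\sqrt3-1$. We also obtain
$$\mathcal H=\mathcal H_{\rm b}(H)\oplus\mathcal H_{\rm ac}(H)\oplus\mathcal H^-_{\rm ads}(H^*),\qquad \mathcal H_{\rm ac}(H)=\Big(\sum_a\operatorname{Ran}\Omega_a^-\Big)^{\rm cl},$$
where the subspaces are those of [7] and the $\Omega_a^-$ are the channel wave operators. We assume neither smallness nor any spectral property of $H$ or of its subsystems. To our knowledge, multichannel completeness with absorption was not known even for three particles with compactly supported interactions.

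Section 2 introduces the setting, and Section 3 contains the precise statements.

*Notation.* Scalar products are antilinear in the first argument. We write $p=-i\nabla$, $\langle x\rangle=(1+x^2)^{1/2}$ and $\operatorname{Re}A=(A+A^*)/2$. The Sobolev spaces are denoted by $\mathcal H^k$, and the closure of a set $E$ by $E^{\rm cl}$.

## 2. Abstract setting

### 2.1. The model

Let $X$ be a finite-dimensional Euclidean space. Let $(X_a)$ be a finite family of distinct subspaces, closed under intersection and containing $X_{a_{\min}}=X$ and $X_{a_{\max}}=\{0\}$. Set $X^a=X_a^\perp$, and decompose $x=x_a+x^a$ and $p=p_a+p^a$ accordingly. We write $b\le a$ if $X_a\subset X_b$. The sets
$$Y_a=X_a\setminus\bigcup_{b\not\le a}X_b$$
form a partition of $X$, and $Y_a$ is open and of full measure in $X_a$.

On $\mathcal H=L^2(X)$ we consider
$$H=\tfrac12p^2+V=K-iW,\qquad V=\sum_aV_a(x^a),\qquad W=\sum_aW_a,\qquad W_a=-\operatorname{Im}V_a,$$
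with $V_{a_{\min}}=0$. Under Hypothesis 1 below, $K$ is self-adjoint on $\mathcal H^2$ and $W$ is bounded. The subsystem and cluster Hamiltonians are
$$H^a=\tfrac12(p^a)^2+\sum_{b\le a}V_b\ \text{ on }L^2(X^a),\qquad H_a=\tfrac12p_a^2+H^a,\qquad K_a=\operatorname{Re}H_a .$$
The operator $H^a$ is of the same type as $H$, with the subspaces $(X_b\cap X^a)_{b\le a}$. By convention $L^2(\{0\})=\mathbb C$.

### 2.2. Spectral subspaces, channels

Following [7], the space $\mathcal H^\pm_{\rm ads}(H)$ of asymptotically disappearing states is the closure of $\{\varphi: e^{-itH}\varphi\to0\text{ as }t\to\pm\infty\}$. The space $\mathcal H_{\rm ac}(H)$ is the closure of the set of $\varphi$ such that
$$\int_{\mathbb R}|\langle\psi,e^{-itH}\varphi\rangle|^2dt\le c_\varphi\|\psi\|^2\qquad\text{for all }\psi\in\mathcal H.\tag{2.1}$$

The space of bound states $\mathcal H_{\rm b}(H)$ is the closed span of the eigenvectors of $K$ annihilated by every $W_a$. If all $W_a\ge0$, these are exactly the eigenvectors of $H$, or of $H^*$, with real eigenvalues, as one sees from $\operatorname{Im}\langle\psi,H\psi\rangle=0$.

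The channel spaces and the Dollard dynamics are
$$\mathcal E_a=L^2(X_a)\otimes\mathcal H_{\rm b}(H^a),\qquad S_a(t)=\exp\Big(-itK_a-i\int_0^tI_a(sp_a)\,ds\Big).$$
Here $I_a(x)=\sum_{b\not\le a}V^{\rm l}_b(x^b)$, where $V_b^{\rm l}$ is the long-range part of $V_b$. Thus $\mathcal E_{a_{\min}}=\mathcal H$ and $\mathcal E_{a_{\max}}=\mathcal H_{\rm b}(H)$.

### 2.3. The asymptotic space

Let $\mathcal B$ be the Banach space of bounded functions $w:[1,\infty)\to\mathcal H$, modulo those tending to $0$, with the norm
$$\|w\|_{\mathcal B}=\limsup_{t\to\infty}\|w(t)\|.$$
A family of operators which is uniformly bounded for large $t$ acts on $\mathcal B$ pointwise.

An *external field* is a smooth real function $Z$ on $[1,\infty)\times X$ such that
$$|\partial_t^k\partial_x^\alpha Z|\le C_{k,\alpha}\,t^{-\mu-k-|\alpha|},$$
with $\mu$ as in Hypothesis 1. Suppose that $W\ge0$, and let $U(t,s)$ be the propagator of $H+Z(t,x)$. An *orbit* is a function $u(t)=U(t,1)\varphi$. It is called *regular* if $\varphi\in\mathcal H^2$. We denote by $\mathcal K(H+Z)$, or simply $\mathcal K$, the closure of the set of orbits in $\mathcal B$.

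The norm of an orbit is non-increasing. By polarization and density, $\mathcal K$ is therefore a Hilbert space with scalar product $\lim_{t\to\infty}\langle w(t),w'(t)\rangle$. This is a version of the isometric asymptote from the theory of contractions [19].

## 3. Assumptions and main results

### 3.1. Hypotheses

**Hypothesis 1 (Potentials).** There are $\mu\in(\sqrt3-1,1]$ and $\sigma>1/\mu$ such that $V_a=V_a^{\rm l}+V_a^{\rm s}$, where

1. $V_a^{\rm l}$ is real and smooth, and $|\partial^\alpha V_a^{\rm l}(y)|\le C_\alpha\langle y\rangle^{-\mu-|\alpha|}$;
2. $V_a^{\rm s}(1-\Delta)^{-1}$ is compact on $L^2(X^a)$, $\operatorname{Im}V_a^{\rm s}$ is bounded, and $V_a^{\rm s}(y)=O(|y|^{-\sigma})$ as $|y|\to\infty$.

If the long-range parts vanish or are of Coulomb type, any $\sigma>1$ is allowed.

**Hypothesis 2 (Dissipativity).** $W_a\ge0$ for all $a$.

### 3.2. Main results

**Theorem 3.1.** *Suppose that Hypotheses 1 and 2 hold. For every $\varphi\in\mathcal H$ there are unique $\varphi_a\in\mathcal E_a$ such that*
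$$\lim_{t\to+\infty}\Big\|e^{-itH}\varphi-\sum_aS_a(t)\varphi_a\Big\|=0.\tag{3.1}$$
*The map $\Omega:\varphi\mapsto(\varphi_a)$ has dense range in $\bigoplus_a\mathcal E_a$, and*
$$\sum_a\|\varphi_a\|^2=\lim_{t\to+\infty}\|e^{-itH}\varphi\|^2.$$
*Moreover, $e^{itK}e^{-itH}$ converges strongly as $t\to+\infty$.*

In particular, the probability of absorption and the probabilities of the channels add up to one. The next theorem gives the spectral decomposition.

**Theorem 3.2.** *Suppose that Hypotheses 1 and 2 hold. The wave operators*
$$\Omega_a^-=\operatorname*{s-lim}_{t\to+\infty}e^{-itH}S_a(-t)\big|_{\mathcal E_a}$$
*exist and satisfy $e^{-isH}\Omega_a^-=\Omega_a^-e^{-isK_a}$. The map $(\psi_a)\mapsto\sum_a\Omega_a^-\psi_a$ is injective, and*
$$\mathcal H_{\rm ac}(H)=\Big(\sum_{a\ne a_{\max}}\operatorname{Ran}\Omega_a^-\Big)^{\rm cl}=\big(\mathcal H_{\rm b}(H)\oplus\mathcal H^-_{\rm ads}(H^*)\big)^\perp .$$

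This is the many-body counterpart of the identity $\mathcal H_{\rm ac}(H)=\mathcal H_{\rm p}(H^*)^\perp$ of [7]. Two features of the statement are forced.

First, the closure cannot be removed. In [8] the term asymptotic completeness includes closedness of the range, and that property is shown there to fail for $N=2$ in the presence of a real resonance.

Second, the disappearing states cannot be replaced by generalized eigenvectors. Suppose that only one pair among three particles interacts, and that this pair has a non-real eigenvalue. Then $H$ has disappearing states but no eigenvalue.

We can also allow imaginary parts of both signs. Let $G=\sum_a\max(\operatorname{Im}V_a,0)$ be the gain.

**Theorem 3.3.** *Suppose that Hypothesis 1 holds. If $\int_0^\infty\|G^{1/2}e^{-itH}\varphi\|^2dt<\infty$, then (3.1) holds with unique $\varphi_a\in\mathcal E_a$.*

We make no claim about solutions with infinite gain. Our last theorem shows that the decay exponent $1$ for the absorption cannot be lowered.

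**Theorem 3.4.** *Let $0<\sigma<1$. There are a function $W$ on $\mathbb R^2$ with $0\le W\le C\langle x\rangle^{-\sigma}$, and $\varphi\in L^2(\mathbb R^2)$, such that $H=\frac12p^2-iW$ satisfies*
$$\liminf_{t\to\infty}\|\mathbf 1_{\Gamma_t}e^{-itH}\varphi\|>0,\qquad\Gamma_t=\{t\le x_1\le2t,\ |x_2|\le3\sqrt t\}.$$

Here $\mathcal H_{\rm b}(H)=\{0\}$, and $\mathbf 1_{\Gamma_t}e^{-itp^2/2}\to0$ strongly. Hence (3.1) fails.

### 3.3. Application to the optical model and to Lindblad equations

Consider (1.1) in $\mathbb R^3$, with
$$V_{jk}(x)=\frac{e_je_k}{|x|}+v_{jk}(x),\qquad|v_{jk}(x)|\le C\langle x\rangle^{-\sigma},\quad\sigma>1,\qquad\operatorname{Im}v_{jk}\le0 .$$
Take $X=\{\sum m_jx_j=0\}$ with the metric $\sum m_j|x_j|^2$, and let $a$ run over the cluster decompositions. Both hypotheses hold with $\mu=1$. Theorems 3.1 and 3.2 thus apply for all masses, charges and coupling strengths.

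Capture can also be described by a trace-preserving dynamics [2, 6]. The completeness results of [6] need a bound on the coupling. No such bound is needed when each jump lowers the number of particles.

**Proposition 3.5.** *Let $H=K-iW$ be the direct sum of $n$ operators satisfying Hypotheses 1 and 2, possibly on different configuration spaces. Let $L_k$ be bounded operators with $\sum_kL_k^*L_k=2W$, which map the $j$-th summand into the sum of those of index less than $j$. Let $\rho(t)$ be a density matrix solving, in integral form,*
$$\partial_t\rho=-i(H\rho-\rho H^*)+\sum_kL_k\rho L_k^*.$$
*Then $e^{itK}\rho(t)e^{-itK}$ converges in trace norm as $t\to+\infty$.*

### 3.4. Organisation of the paper and ingredients of the proof

The induction over subsystems in external fields, and the confinement of slow states to a region $|x|\lesssim t^\gamma$, follow Dereziński [4, 5]. The convex functions we use are those of Yafaev [20], related to Graf's construction [12]. Lemma 4.3 takes the place of the Deift–Simon wave operators [3], and its proof is an argument of Kato smoothness type [14].

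Absorption causes three difficulties.

- The backward evolution is unbounded. We therefore compare dynamics through inclusions between the spaces $\mathcal K$.
- Energy cutoffs are not conserved, and the usual propagation observables produce terms $\langle Wu,pu\rangle$ which dissipation does not control. We use instead bounded, band-limited functions of a radial velocity. They commute with the absorption up to integrable errors, and a difference of two of them is localized in one channel (Section 4).
- The Mourre estimate concerns $K$ rather than $H$. We apply it on $\mathcal K$, where time translation is unitary, through a virial argument with finite dilations (Section 5).

Section 6 completes the proofs of Theorems 3.1–3.3. The Mourre estimate is the only result of $N$-body theory that we quote. Appendix A contains three technical proofs, and Appendix B proves Theorem 3.4 and Proposition 3.5.

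## 4. Monotone observables

Hypotheses 1 and 2 are in force from now on, unless stated otherwise. After lowering $\mu$ slightly, we may assume that $\mu<1$. For a small $\varepsilon>0$, set
$$\gamma=\mu-\varepsilon,\qquad\delta_0=\mu-4\varepsilon,\qquad\nu=1-\mu+3\varepsilon .$$
Then
$$2-\delta_0-\nu=\gamma+\nu-\varepsilon=1+\mu-\gamma=1+\varepsilon.\tag{4.1}$$
We fix $\varepsilon$ so small that $\nu<\delta_0$ and
$$\min\{\delta_0\sigma,\ \delta_0(1+\mu)-\nu,\ 3(\delta_0-\nu),\ 2\gamma-\nu\}\ge1+\varepsilon.\tag{4.2}$$
This is possible because at $\varepsilon=0$ the four numbers are $\mu\sigma$, $\mu^2+2\mu-1$, $6\mu-3$ and $3\mu-1$, which all exceed $1$.

### 4.1. Orbits

**Lemma 4.1.** *Let $1\le s\le t$.*

*(a) $\|U(t,s)\|\le1$, and*
$$\int_s^t\|W^{1/2}U(\tau,s)\varphi\|^2d\tau\le\tfrac12\|\varphi\|^2,\qquad\int_s^t\|W^{1/2}U(t,\tau)^*\varphi\|^2d\tau\le\tfrac12\|\varphi\|^2 .$$

*(b) $U(t,s)$ and $U(t,s)^*$ are bounded on $\mathcal H^2$, uniformly in $s\le t$.*

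*(c) A function $w$ belongs to $\mathcal K$ if and only if $\lim_{s\to\infty}\sup_{t\ge s}\|w(t)-U(t,s)w(s)\|=0$.*

*(d) Suppose that $\partial_tw+i(H+Z)w=f+W^{1/2}g$ in Duhamel's sense, with $f\in L^1(dt;\mathcal H)$ and $g\in L^2(dt;\mathcal H)$. Then $w\in\mathcal K$.*

*Proof.* Part (a) follows by differentiating the squared norms. Since $Z$ is a bounded perturbation which is $C^1$ in $t$, a solution $u$ with data in $\mathcal H^2$ is continuous in $\mathcal H^2$ and $C^1$ in $\mathcal H$. It satisfies
$$\dot u(t)=U(t,s)\dot u(s)-i\int_s^tU(t,\tau)(\partial_\tau Z)u(\tau)\,d\tau .$$
Now $\|\partial_\tau Z\|_\infty$ is integrable, and $\|u\|+\|\dot u\|$ is equivalent to $\|u\|_{\mathcal H^2}$. This gives (b) for $U$, and the adjoint is treated in the same way.

The condition in (c) holds for orbits and passes to limits in $\mathcal B$. It is sufficient because $U(\cdot,s)w(s)$ is an orbit, $U(s,1)$ being invertible. In (d), duality and (a) bound the supremum in (c) by $\int_s^\infty\|f\|+(\int_s^\infty\|g\|^2)^{1/2}$. ∎

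Parts (a), (c) and (d) hold for any self-adjoint $K$, any bounded $W\ge0$, and any bounded, strongly continuous self-adjoint family $Z(t)$.

### 4.2. Comparison of two dynamics

Let $D_0=\partial_t+i[\frac12p^2,\,\cdot\,]$.

**Definition 4.2.** Let $\Phi(t)$, $t\ge t_0$, be self-adjoint operators with $\|\Phi(t)\|\le1$. Suppose that they are uniformly bounded on $\mathcal H^2$, and that $t\mapsto\Phi(t)\varphi$ is $C^1$ in $\mathcal H$ for $\varphi\in\mathcal H^2$. We call $\Phi$ *monotone* for $H+Z$, with constant $c$, if

- **(M1)** $D_0\Phi\ge-c\,t^{-1-\varepsilon}\langle p\rangle^4$ as forms on $\mathcal H^2$;
- **(M2)** $\|[Z,\Phi]\|$, $\|[\operatorname{Re}V_a,\Phi]\|$, $\|[W_a,\Phi]\|$ and $\|[W_a^{1/2},\Phi]\|^2$ are at most $c\,t^{-1-\varepsilon}$, for all $a$.

**Lemma 4.3.** *(i) If $\Phi$ is monotone and $u$ is a regular orbit, then*
$$\langle u,\Phi u\rangle(s)\le\langle u,\Phi u\rangle(t)+e(s),\qquad t\ge s\ge t_0,$$
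*where $e$ depends only on $u$ and $c$, and $e(s)\to0$ as $s\to\infty$.*

*(ii) Let $H+Z$ and $H'+Z'$ be two systems with the same subspaces $X_a$. Let $\Phi_1,\Phi_2$ be monotone for both, and set $\Psi=\Phi_1-\Phi_2$. If $\|(H'+Z'-H-Z)\Psi\|=O(t^{-1-\varepsilon})$, then*
$$\Psi\,\mathcal K(H+Z)\subset\mathcal K(H'+Z').$$

*Proof.* The form $Q_\tau=D_0\Phi+c\tau^{-1-\varepsilon}\langle p\rangle^4$ is non-negative. We have
$$\frac d{d\tau}\langle u,\Phi u\rangle=\big\langle u,(D_0\Phi+i[\operatorname{Re}V+Z,\Phi])u\big\rangle-2\sum_a\operatorname{Re}\langle W_a^{1/2}u,W_a^{1/2}\Phi u\rangle .$$
Commuting $W_a^{1/2}$ with $\Phi$ gives
$$\Big|\frac d{d\tau}\langle u,\Phi u\rangle-Q_\tau(u,u)\Big|\le3\|W^{1/2}u\|^2+Cc\,\tau^{-1-\varepsilon}\|u\|_{\mathcal H^2}^2.\tag{4.3}$$
The right side is integrable by Lemma 4.1. This proves (i), and also that $\int^\infty Q_\tau(u,u)\,d\tau<\infty$.

For (ii), let $U'$ be the propagator of the second system, and let $v(\tau)=U'(t,\tau)^*\psi$ with $\psi\in\mathcal H^2$. The same computation applies to $v$, with the opposite sign in front of the absorption term. So (4.3) holds for $v$, with $W'$ in place of $W$, and
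$$\int_s^tQ_\tau(v,v)\,d\tau\le C\|\psi\|^2_{\mathcal H^2}$$
uniformly in $s$ and $t$. Next,
$$\frac d{d\tau}\langle v,\Psi u\rangle=\big\langle v,\big(D_0\Psi+i[V+Z,\Psi]+i(H'+Z'-H-Z)\Psi\big)u\big\rangle .$$
This equals $Q^{1}_\tau(v,u)-Q^{2}_\tau(v,u)+O(\tau^{-1-\varepsilon})\|\psi\|_{\mathcal H^2}$, where $Q^j$ is the form associated with $\Phi_j$. Integrating and using the Cauchy–Schwarz inequality for $Q^1$ and $Q^2$, we get
$$\big|\big\langle\psi,\Psi(t)u(t)-U'(t,s)\Psi(s)u(s)\big\rangle\big|\le\tilde e(s)\|\psi\|_{\mathcal H^2},$$
with $\tilde e(s)\to0$ independent of $t$ and $\psi$.

Choose $\psi=\Psi(t)u(t)-U'(t,s)\Psi(s)u(s)$, which is uniformly bounded in $\mathcal H^2$. Lemma 4.1(c) then gives $\Psi u\in\mathcal K(H'+Z')$. Regular orbits are dense in $\mathcal K(H+Z)$, so (ii) follows. ∎

### 4.3. Functions of the radial velocity

We call $m\in C^\infty(X)$ *admissible* if it is convex, is homogeneous of degree one outside a compact set, satisfies $m(x)\ge|x|$, and if for some $\kappa>0$ and all $b$,
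$$m(x)=m(x_b)\quad\text{whenever }|x^b|\le\kappa .$$

**Lemma 4.4.** *Let $a\ne a_{\max}$ and $y\in Y_a$. There are admissible functions $m,m'$, with the same $\kappa$, such that $m'(y)>m(y)$ and $m'=m$ on $\{|x^b|\le\kappa\}$ for every $b\not\le a$.*

*Proof.* See Appendix A. ∎

For admissible $m$ and $\delta\in\{\delta_0,1\}$, set
$$r(t,x)=t^\delta m(x/t^\delta),\qquad B=D_0r=\partial_tr+\operatorname{Re}(\nabla r\cdot p).$$
For fixed $t$, the operator $B$ is self-adjoint. If $x(s)$ is the trajectory of the vector field $\nabla r(t,\cdot)$ starting at $x$, then
$$(e^{isB}\varphi)(x)=\exp\Big(\int_0^s\big(i\partial_tr+\tfrac12\Delta r\big)(t,x(s'))\,ds'\Big)\,\varphi(x(s)).\tag{4.4}$$
Along a trajectory starting in the slab $\{|x^b|\le\kappa t^\delta\}$, the component $x^b$ is constant. This has two consequences.

- **(L1)** A function of $x^b$ supported in the slab commutes with every bounded function of $B$.
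- **(L2)** If $m=m'$ on $\{|x^b|\le\kappa\}$, then $\mathbf 1_{\{|x^b|\le\kappa t^\delta\}}\big(h(B')-h(B)\big)=0$ for every bounded Borel function $h$.

Fix a real function $f(\lambda)=\int\hat f(s)e^{is\lambda}ds$ with $\hat f\in C_c^\infty(\mathbb R)$ and $\int f^2=1$. Set $F(\lambda)=\int_{-\infty}^\lambda f^2$ and $\bar F=1-F$. Since $f$ is entire, $F$ increases strictly from $0$ to $1$. With $\omega=\hat f*\hat f$,
$$F(\lambda)=F(0)+\int\omega(s)\frac{e^{is\lambda}-1}{is}\,ds.\tag{4.5}$$
As $\nabla r$ is bounded and $\omega$ has compact support, (4.4) gives a third property.

- **(L3)** For $\ell>0$ and $\theta\in\mathbb R$, the operator $F(\ell B-\theta)$ enlarges supports by a distance at most $C\ell$.

Finally, fix a smooth non-decreasing $g$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, such that $\sqrt{gg'}$ is smooth.

**Lemma 4.5.** *Given $H+Z$ and $m$, there are $t_0$ and $c$ such that the following families are monotone with constant $c$:*

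*(A) $F(\ell B-\theta)$ for $t\ge\max(t_0,\ell^{1/\nu})$, for all constants $\ell\ge1$ and $\theta\in\mathbb R$;*

*(B) $F(t^\nu B-t^\varepsilon)$ for $t\ge t_0$.*

**Lemma 4.6.** *Let $\delta=\delta_0$, $\beta=t^\nu B-t^\varepsilon$ and $g_M=g(r/(Mt^\gamma))$. Then $-g_M\bar F(\beta)g_M$ is monotone, with $t_0$ and $c$ independent of $M\ge1$.*

*Proof.* Both lemmas are proved in Appendix A. ∎

**Lemma 4.7.** *Let $h$ be continuous on $[-\infty,\infty]$ and let $w\in\mathcal K$. Then $h(B)w=h(r/t)w\in\mathcal K$. Moreover,*
$$\lim_{R\to\infty}\|\mathbf 1_{\{|x|\ge Rt\}}w\|_{\mathcal B}=0.\tag{4.6}$$

*Proof.* Lemma 4.3(ii), with $\Phi_1=F(B)$ and $\Phi_2=0$, shows that $F(B)\mathcal K\subset\mathcal K$. Since $h$ is a uniform limit of polynomials in $F$, we get $h(B)\mathcal K\subset\mathcal K$.

By density, it suffices to prove the other claims for an orbit $u$ with $u(1)\in C_c^\infty$. Then $B^2u$ is bounded. So $Bu$ is the limit in $\mathcal B$ of the truncations $h_n(B)u$, and $Bu\in\mathcal K$. Since $r$ commutes with all potentials,
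$$r(t)u(t)=U(t,1)r(1)u(1)+\int_1^tU(t,\tau)B(\tau)u(\tau)\,d\tau .$$
(To justify this, replace $r$ by $n\arctan(r/n)$ and let $n\to\infty$.) Hence $\|xu(t)\|=O(t)$, which gives (4.6).

Dividing by $t$ and applying Lemma 4.1(c) to $Bu$, we also get $(B-r/t)u\to0$. By Duhamel's formula,
$$\|(e^{isB}-e^{isr/t})u\|\le|s|\,\|(B-r/t)u\|+Cs^2/t .$$
A representation like (4.5) now gives $h(B)u-h(r/t)u\to0$ when $h'\in C_c^\infty$. The general case follows by uniform approximation. ∎

## 5. States with zero velocity

Let $\mathcal K_0(H+Z)$ be the closed subspace of those $w\in\mathcal K(H+Z)$ for which $\mathbf 1_{\{|x|\ge\eta t\}}w=0$ in $\mathcal B$ for every $\eta>0$. In this section we identify it, assuming that $X\ne\{0\}$.

### 5.1. Removal of the external field

**Proposition 5.1.** *If two external fields satisfy $Z(t,0)=Z'(t,0)$, then $\mathcal K_0(H+Z)=\mathcal K_0(H+Z')$.*

*Proof.* Let $w\in\mathcal K_0(H+Z)$. Fix an admissible $m$, and take $\delta$, $\beta$ and $g_M$ as in Lemma 4.6. Since $0\le r\le C(t^{\delta_0}+|x|)$, Lemma 4.7 gives $h(B)w=h(0)w$.

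*Step 1.* Let $u$ be a regular orbit. For large fixed $s$, apply Lemma 4.3(i) to the family $F(s^\nu B(t)-s^\varepsilon)$, $t\ge s$. Its constant does not depend on $s$. Letting $t\to\infty$ gives
$$\|F(\beta(s))^{1/2}u(s)\|^2\le\big(\|u-w\|_{\mathcal B}+F(-s^\varepsilon)^{1/2}\|w\|_{\mathcal B}\big)^2+e(s).$$
Let $s\to\infty$ and then $u\to w$. We obtain $F(\beta)w=0$, that is, $\bar F(\beta)w=w$.

*Step 2.* Set $\Phi_M=g_M\bar F(\beta)g_M$, so that $0\le\Phi_M\le1$. For a regular orbit $u$, Lemmas 4.3(i) and 4.6 give
$$\|\Phi_Mu\|_{\mathcal B}^2\le\|g_M(s)u(s)\|^2+e(s).$$
Let $M\to\infty$ and then $s\to\infty$. It follows that $\Phi_Mu\to0$ in $\mathcal B$, and by density that $\Phi_Mw\to0$. Hence $\Psi_Mw\to w$, where $\Psi_M=\bar F(\beta)-\Phi_M$.

*Step 3.* The family $\Psi_M$ is the difference of the monotone families $-\Phi_M$ and $F(\beta)-1$. Also,
$$\Psi_M=(1-g_M)\bar F(\beta)+g_M\bar F(\beta)(1-g_M).$$
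By (L3), functions in its range are supported in $\{|x|\le C_Mt^\gamma\}$. On this set $|Z-Z'|\le C_M't^{\gamma-1-\mu}=C_M't^{-1-\varepsilon}$. Lemma 4.3(ii) yields $\Psi_Mw\in\mathcal K(H+Z')$, and therefore $w\in\mathcal K_0(H+Z')$. The reverse inclusion follows by symmetry. ∎

### 5.2. A virial argument

Let $A=\operatorname{Re}(x\cdot p)$ and $\Lambda_s=e^{isA}$. For $P=K$ or $P=W$, let $\mathfrak q_P$ be the form $i[P,A]$ on $\mathcal H^2$, with the derivatives of the $V_a^{\rm s}$ moved onto the arguments by integration by parts. Then
$$\frac d{ds}\langle\Lambda_s\varphi,P\Lambda_s\psi\rangle=\mathfrak q_P(\Lambda_s\varphi,\Lambda_s\psi).\tag{5.1}$$
Because $\sigma>1$, the function $\langle x^a\rangle V_a^{\rm s}$ is $\Delta$-compact on $L^2(X^a)$, and so has relative bound zero. Consequently $\mathfrak q_P$ is bounded on $\mathcal H^2$, and on bounded subsets of $\mathcal H^2$ it is uniformly continuous for the norm of $\mathcal H$.

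We use the Mourre estimate in the following form ([11, 15]; see also [5, Chapter 6]).

> *Suppose that, for $v_a=\operatorname{Re}V_a$, the operators $v_a(1-\Delta)^{-1}$ and $(1-\Delta)^{-1}(x^a\cdot\nabla v_a)(1-\Delta)^{-1}$ are compact on $L^2(X^a)$. Then the set $\mathcal T$ of thresholds and eigenvalues of $K$ is closed and countable. Every real $\lambda\notin\mathcal T$ lies in an open interval $O$ such that, for some $c_0>0$,*
> $$\mathfrak q_K(\psi,\psi)\ge c_0\|\psi\|^2\qquad\text{for all }\psi\in\operatorname{Ran}\mathbf 1_O(K).\tag{5.2}$$

Its assumptions follow from Hypothesis 1.

**Proposition 5.2.** $\mathcal K_0(H+Z)=\big\{e^{-itK-i\int_1^tZ(s,0)ds}\psi:\ \psi\in\mathcal H_{\rm b}(H)\big\}$.

*Proof.* By Proposition 5.1 we may replace $Z$ by $Z(t,0)$, and after removing a phase we may take $Z=0$. The right side is then a closed subspace of $\mathcal K_0(H)$. We prove the opposite inclusion.

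*Step 1: the asymptotic energy.* The translations $w\mapsto w(\cdot+s)$ form a strongly continuous unitary group $e^{-isH^+}$ on $\mathcal K$, which preserves $\mathcal K_0$. For an orbit $u$, Duhamel's formula and Lemma 4.1(a) give
$$u(t+s)-e^{-isK}u(t)\to0\qquad(t\to\infty),$$
locally uniformly in $s$. By Fourier transformation and density, $h(H^+)w=h(K)w$ for all $h\in C_c^\infty(\mathbb R)$ and $w\in\mathcal K$.

*Step 2: no spectrum outside $\mathcal T$.* Let $w\in\mathcal K_0$ and $h\in C_c^\infty(O)$, with $O$ as in (5.2). Set $w_1(t)=h(K)w(t)$. This function is bounded in $\mathcal H^2$ and belongs to $\mathcal K_0$. We claim that $w_1=0$.

Choose orbits $u_n'\to(H^+-i)w_1$ in $\mathcal K$, and set
$$u_n=(H-i)^{-1}u_n'=i\int_0^\infty e^{-s}u_n'(\cdot+s)\,ds=(H^+-i)^{-1}u'_n .$$
These are regular orbits converging to $w_1$, and $\limsup_{t\to\infty}\|u_n(t)\|_{\mathcal H^2}$ is bounded uniformly in $n$.

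Let $\chi\in C_c^\infty(X)$ equal $1$ near $0$. For every $\eta>0$ we have $w_1=\chi(x/\eta t)w_1$ in $\mathcal B$, and $\|A\chi(x/\eta t)w_1(t)\|\le C(1+\eta t)$. Therefore
$$\limsup_{T\to\infty}\ \sup_{T\le t\le2T,\ |s|\le1/T}\|\Lambda_su_n(t)-w_1(t)\|\le\|u_n-w_1\|_{\mathcal B}.\tag{5.3}$$
With $u=u_n$ and $\theta=1/T$, the Schrödinger equation and (5.1) give
$$\langle u,\Lambda_\theta u\rangle\Big|_T^{2T}=i\int_T^{2T}\!\!\int_0^\theta\mathfrak q_K(\Lambda_{s-\theta}u,\Lambda_su)\,ds\,dt-\int_T^{2T}\big(\langle Wu,\Lambda_\theta u\rangle+\langle\Lambda_{-\theta}u,Wu\rangle\big)dt.\tag{5.4}$$

By (5.1) for $W$, we have $\|W^{1/2}\Lambda_{\pm\theta}u\|^2\le\|W^{1/2}u\|^2+C/T$. The integral of this quantity over $[T,2T]$ is bounded, whereas $\int_T^{2T}\|W^{1/2}u\|^2dt\to0$. So the last integral in (5.4) tends to $0$ as $T\to\infty$.

Take imaginary parts in (5.4), and let first $T\to\infty$ and then $n\to\infty$. By (5.3) the left side tends to $0$. The double integral is an average. By (5.2), (5.3) and the uniform continuity of $\mathfrak q_K$, the lower limit of its real part is at least $c_0\|w_1\|^2_{\mathcal B}$. This proves the claim.

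*Step 3: eigenvectors.* The spectral measure of $H^+|_{\mathcal K_0}$ is thus carried by the countable set $\mathcal T$, and $\mathcal K_0$ is spanned by eigenvectors of $H^+$. By the mean ergodic theorem, applied on $\mathcal K$ and on $\mathcal H$, the projection $\mathbf 1_{\{\lambda\}}(H^+)$ maps the orbit of $\varphi$ to the orbit of
$$\lim_{T\to\infty}\frac1T\int_0^Te^{is(\lambda-H)}\varphi\,ds\in\operatorname{Ker}(H-\lambda)\subset\mathcal H_{\rm b}(H).$$
Since orbits are dense in $\mathcal K$, the proposition follows. ∎

## 6. Asymptotic completeness and spectral subspaces

In an external field, the channels are described by
$$S_a^Z(t)=S_a(t)\,e^{-i\int_1^tZ(s,sp_a)ds},\qquad\mathcal C_a(H+Z)=\{S_a^Z(\cdot)\varphi:\varphi\in\mathcal E_a\}\subset\mathcal B .$$
Theorems 3.1–3.3 will follow from the next statement.

**Proposition 6.1.** *For every external field $Z$, we have $\mathcal K(H+Z)=\sum_a\mathcal C_a(H+Z)$.*

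### 6.1. Motion of the clusters

We recall a standard estimate of long-range scattering theory (see [5]). If $q$ is smooth with bounded derivatives, then
$$\|(q(x)-q(tp_a+x^a))\varphi\|\le C\|\nabla q\|_\infty\|(x_a-tp_a)\varphi\|+Ct\|\nabla^2q\|_\infty\|\varphi\|.\tag{6.1}$$
Indeed, the components of $z_s=sx_a+(1-s)tp_a+x^a$ commute, and
$$\frac d{ds}q(z_s)=\nabla_aq(z_s)\cdot(x_a-tp_a)+\frac{it}2\Delta_aq(z_s).$$

**Lemma 6.2.** *For bounded continuous $q$ and $\varphi\in\mathcal E_a$, we have $q(x/t)S_a^Z\varphi=S_a^Zq(p_a)\varphi$ in $\mathcal B$. If $a\ne b$ and $\varphi'\in\mathcal E_b$, then $\langle S_a^Z(t)\varphi,S_b^Z(t)\varphi'\rangle\to0$. In particular, $\sum_a\mathcal C_a$ is closed and isometric to $\bigoplus_a\mathcal E_a$.*

*Proof.* By density, take $\varphi=\phi\otimes\psi$, where $\hat\phi\in C_c^\infty(Y_a)$ and $\psi$ is an eigenvector. Differentiating the phase in momentum space gives $\|(x_a-tp_a)S_a^Z\varphi\|=O(t^{1-\mu})$. For $q\in C_c^\infty$, the first claim follows from (6.1) and dominated convergence. For general $q$, insert a cutoff equal to $1$ on $\operatorname{supp}\hat\phi$ and approximate uniformly.

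For the second claim, take $\varphi'$ of the same form. The two momentum supports are disjoint compact subsets of $X$. Apply the first claim with $q$ equal to $1$ on one of them and to $0$ on the other. ∎

**Lemma 6.3.** *Suppose that Proposition 6.1 holds for $H^a$. Then, for every external field $Z$ on $X$,*
$$\mathcal K(H_a+Z)=\sum_{b\le a}\mathcal C_b(H_a+Z).$$

*Proof.* Let $\widehat{\mathcal K}$ be the closure of the set of orbits of $H_a+Z(t,tp_a+x^a)$. For $k\in X_a$, the unitary $e^{ik\cdot(x_a-tp_a)}$ commutes with $\partial_t+iH_a$, and it translates both $x_a$ and $tp_a$ by $-tk$. Its commutators with $Z(t,x)$ and with $Z(t,tp_a+x^a)$ are therefore $O(|k|t^{-\mu})$.

Apply Duhamel's formula and let $k\to0$. For either dynamics, an orbit with $u(1)\in C_c^\infty$ satisfies $\|(x_a-tp_a)u(t)\|=O(t^{1-\mu})$. By (6.1),
$$\|(Z(t,x)-Z(t,tp_a+x^a))u(t)\|=O(t^{-2\mu}).$$
This is integrable, so Lemma 4.1(d) gives $\mathcal K(H_a+Z)=\widehat{\mathcal K}$.

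Now diagonalize $p_a$. Up to the phase $e^{-it\xi^2/2}$, the second dynamics acts in the fibre $p_a=\xi$ as that of $H^a+Z_\xi$, where $Z_\xi(t,x^a)=Z(t,t\xi+x^a)$ is an external field on $X^a$. For $b\le a$, the channel dynamics of $H_a+Z$ decomposes in the same way into those of $H^a+Z_\xi$. Denote its fibres by $S_{b,\xi}(t)$.

Let $u$ be an orbit of the second dynamics. By assumption, for almost every $\xi$,
$$u(t,\xi)-\sum_{b\le a}S_{b,\xi}(t)\varphi_b(\xi)\to0,\qquad\sum_b\|\varphi_b(\xi)\|^2\le\|u(1,\xi)\|^2 .$$
By Lemma 6.2, $\varphi_b(\xi)$ is the weak limit of the projection of $S_{b,\xi}(t)^*u(t,\xi)$ onto the channel space. It is therefore measurable in $\xi$. Dominated convergence gives $u\in\sum_{b\le a}\mathcal C_b$, and this sum is closed.

Conversely, almost every fibre of an element of $\mathcal C_b$ satisfies the criterion of Lemma 4.1(c). By dominated convergence so does the element itself, and it belongs to $\widehat{\mathcal K}$. ∎

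### 6.2. Proof of Proposition 6.1

We argue by induction on $\dim X$, the case $X=\{0\}$ being trivial. Write $\mathcal K=\mathcal K(H+Z)$ and $\mathcal C=\sum_a\mathcal C_a(H+Z)$.

Let $y\ne0$, and let $a\ne a_{\max}$ be the index with $y\in Y_a$. Take $m,m',\kappa$ from Lemma 4.4, and let $B,B'$ be the associated operators with $\delta=1$. Set
$$\Psi=F(B')-F(B),\qquad q_y=F\circ m'-F\circ m .$$
Then $q_y(y)>0$, and $q_y$ vanishes on $\{|x^b|\le\kappa\}$ for $b\not\le a$. By Lemma 4.7, $\Psi$ acts on the asymptotic space of any system as $q_y(x/t)$. In particular, $q_y(x/t)$ is a bounded self-adjoint operator on $\mathcal K$.

Let $\chi$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Define the external field
$$Z_y=Z+\sum_{b\not\le a}\chi\big(|x^b|/(\kappa t)\big)V_b^{\rm l}(x^b).$$
By (L2),
$$(H+Z-H_a-Z_y)\Psi=\sum_{b\not\le a}V_b^{\rm s}\,\mathbf 1_{\{|x^b|>\kappa t\}}\Psi=O(t^{-\sigma}).$$
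Applying Lemma 4.3(ii) in both directions, we get
$$q_y(x/t)\,\mathcal K\subset\mathcal K(H_a+Z_y),\qquad q_y(x/t)\,\mathcal K(H_a+Z_y)\subset\mathcal K.\tag{6.2}$$

Let $b\le a$. Where $q_y(p_b)\ne0$, the cutoffs in $Z_y(s,sp_b)$ equal $1$. There the channel dynamics of $H+Z$ and of $H_a+Z_y$ differ only by the time-independent phase $\exp(-i\int_0^1I_a(sp_b)ds)$. By Lemma 6.2,
$$q_y(x/t)\,\mathcal C_b(H_a+Z_y)=q_y(x/t)\,\mathcal C_b(H+Z)\subset\mathcal C_b(H+Z).\tag{6.3}$$
Since $\dim X^a<\dim X$, Lemma 6.3 applies. Together with (6.2) and (6.3), it gives
$$q_y(x/t)^2\,\mathcal K\subset\mathcal C,\qquad S_a^Zq_y(p_a)\mathcal E_a\subset\mathcal K.\tag{6.4}$$

Suppose that $w\in\mathcal K$ is orthogonal to $q_y(x/t)^2\mathcal K$ for all $y\ne0$. Then $q_y(x/t)w=0$ for all $y\neq0$. By compactness, $\mathbf 1_{\{\eta t\le|x|\le Rt\}}w=0$ whenever $0<\eta<R$, and (4.6) shows that $w\in\mathcal K_0$. Proposition 5.2 says that $\mathcal K_0=\mathcal C_{a_{\max}}$. As $\mathcal C$ is closed, the first inclusion in (6.4) now implies $\mathcal K\subset\mathcal C$.

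For $a\ne a_{\max}$, the spaces $q_y(p_a)\mathcal E_a$ with $y\in Y_a$ span a dense subspace of $\mathcal E_a$. The second inclusion in (6.4) thus gives $\mathcal C_a\subset\mathcal K$. Hence $\mathcal C\subset\mathcal K$. ∎

### 6.3. Proof of Theorem 3.1

Take $Z=0$. Proposition 6.1 and Lemma 6.2 identify $\mathcal K(H)$ isometrically with $\bigoplus_a\mathcal E_a$, and orbits are dense in $\mathcal K(H)$. This proves all the assertions but the last.

Proposition 6.1 also applies to $K$, which has the same Dollard dynamics and whose channel spaces contain those of $H$. Hence $\mathcal K(H)\subset\mathcal K(K)$. By unitarity, the orbits of $K$ already form a closed subspace of $\mathcal B$. So every orbit of $H$ is asymptotic to an orbit of $K$. ∎

### 6.4. Proof of Theorem 3.2

The non-negative operators $e^{itH^*}e^{-itH}$ decrease with $t$, so they converge strongly. By density, $e^{itH^*}w(t)$ converges for every $w\in\mathcal K(H)$. For $w=S_a(\cdot)\psi$ with $\psi\in\mathcal E_a$, the limit is $\Omega^*\psi$, by (3.1) and Lemma 6.2.

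Complex conjugation $J$ preserves $\mathcal E_a$, and satisfies $Je^{itH^*}J=e^{-itH}$ and $JS_a(t)J=S_a(-t)$. Hence $\Omega_a^-$ exists and equals $J\Omega^*J|_{\mathcal E_a}$. Injectivity follows from the density of $\operatorname{Ran}\Omega$. Moreover $\operatorname{Ran}\Omega^-_{a_{\max}}=\mathcal H_{\rm b}(H)$, and
$$\Big(\sum_a\operatorname{Ran}\Omega_a^-\Big)^{\rm cl}=(J\operatorname{Ker}\Omega)^\perp=\mathcal H^-_{\rm ads}(H^*)^\perp.\tag{6.5}$$

The intertwining relation holds because $I_a(t\xi)\to0$ as $|t|\to\infty$, for $\xi\in Y_a$. If $a\ne a_{\max}$, then $K_a$ is purely absolutely continuous on $\mathcal E_a$, so vectors $\psi$ with bounded spectral density are dense. For such $\psi$, Plancherel's theorem shows that $\Omega_a^-\psi$ satisfies (2.1). Thus $\operatorname{Ran}\Omega_a^-\subset\mathcal H_{\rm ac}(H)$.

Now let $\varphi$ satisfy (2.1). The integral in (2.1) is unchanged when $\psi$ is replaced by $e^{isH^*}\psi$. It therefore vanishes for $\psi\in\mathcal H^-_{\rm ads}(H^*)$, and then $\langle\psi,\varphi\rangle=0$. If $\psi$ is an eigenvector of $H^*$ with real eigenvalue, the integrand is constant, and again $\langle\psi,\varphi\rangle=0$. So $\mathcal H_{\rm ac}(H)$ is orthogonal to $\mathcal H_{\rm b}(H)$ and to $\mathcal H^-_{\rm ads}(H^*)$. With (6.5), this proves the theorem. ∎

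### 6.5. Proof of Theorem 3.3

Let $\widetilde W=\sum_a|W_a|$ and $\widetilde H=K-i\widetilde W=H-2iG$. This operator satisfies both hypotheses and has the same channel spaces as $H$. The function $u=e^{-itH}\varphi$ solves
$$\partial_tu+i\widetilde Hu=2Gu.$$
Since $G\le\widetilde W$, we can write $2Gu=\widetilde W^{1/2}g$ with $\|g\|\le2\|G^{1/2}u\|\in L^2(dt)$. Lemma 4.1(d) gives $u\in\mathcal K(\widetilde H)$. Proposition 6.1 and Lemma 6.2 conclude the proof. ∎

## Appendix A. Appendix to Section 4

*Proof of Lemma 4.4.* Let $d_c=\dim X_c$ and $d=\dim X$. For small $\eta>0$, set
$$n_c(x)=(1+\eta^{d_c})^{1/2}|x_c|\quad(c\ne a_{\max}),\qquad n_{a_{\max}}(x)=|y|,\qquad n=\max_cn_c .$$
If $c\le a$, then $n_c(y)\le n_a(y)$. If $c\not\le a$, then $y\notin X_c$, so $n_c(y)\le|y|$ for small $\eta$. Thus $n_a(y)=n(y)$.

Let $\kappa=\eta^{d/2}|y|/4$. We claim that there is $\vartheta<1$ such that
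$$|x^b|\le\kappa\ \text{ and }\ b\not\le c\quad\Longrightarrow\quad n_c(x)\le\vartheta\,n(x).\tag{A.1}$$
If $|x|\le|y|/4$, compare with $n_{a_{\max}}$. If $n_c(x)\le|x|$, compare with $n_{a_{\min}}$. In the remaining case, both $|x^b|^2$ and $|x^c|^2$ are at most $\eta^{d_c}|x|^2$. Let $X_{c'}=X_b\cap X_c$, so that $d_{c'}<d_c$. Then
$$|x^{c'}|^2\le C(|x^b|^2+|x^c|^2)\le2C\eta^{d_c}|x|^2,$$
with $C$ depending only on the subspaces. For small $\eta$ this implies $c'\ne a_{\max}$ and
$$n_{c'}(x)^2\ge(1+\eta^{d_c-1})(1-2C\eta^{d_c})|x|^2\ge(1+2\eta^{d_c})|x|^2 .$$
Since $n_c(x)^2\le(1+\eta^{d_c})|x|^2$, this proves (A.1).

Choose $\lambda>1$ with $\lambda^2\vartheta<1$, and a smooth probability density $\varrho$ supported in $[1,\lambda]$. Set
$$m(x)=\int\max_c\big(s_cn_c(x)\big)\prod_c\varrho(s_c)\,ds_c,$$
and define $m'$ in the same way with $n_a$ replaced by $\lambda n_a$.

Both functions are convex, at least $|x|$, and homogeneous for $|x|>\lambda|y|$. Near any given point, the indices with $n_c=0$ at that point can be dropped from the maximum. The substitution $s_c\mapsto s_c/n_c(x)$ in the other variables then shows smoothness.

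By (A.1), on $\{|x^b|\le\kappa\}$ only indices $c\ge b$ can attain the maximum, and for these $n_c(x)=n_c(x_b)$. Hence $m$ and $m'$ are admissible, and they agree on this set when $b\not\le a$. Finally, $m'(y)>m(y)$ because $n_a(y)=n(y)$. ∎

*Proof of Lemma 4.5.* In both cases write $\beta=\ell B-\theta$, where $1\le\ell\le t^\nu$. All constants below are independent of $\ell$ and $\theta$.

Let $m_1=m-x\cdot\nabla m$, which belongs to $C_c^\infty(X)$. A direct computation gives
$$D_0B=t^{-\delta}\Big(p-\frac{\delta x}t\Big)\cdot\nabla^2m\,\Big(p-\frac{\delta x}t\Big)-\delta(1-\delta)t^{\delta-2}m_1-\tfrac14t^{-3\delta}\Delta^2m,$$
where $\nabla^2m$, $m_1$ and $\Delta^2m$ are evaluated at $x/t^\delta$. By convexity, (4.1) and (4.2),
$$\ell\,D_0B\ge-Ct^{-1-\varepsilon}.\tag{A.2}$$

Let $\mathcal D^k$ be the class of differential operators of order at most $k$ whose coefficients $h$ satisfy $|\partial_x^\alpha h|\le C_\alpha t^{-\delta|\alpha|}$. Then
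$$B\in\mathcal D^1,\qquad D_0B\in t^{-\delta}\mathcal D^2,\qquad[\mathcal D^j,\mathcal D^k]\subset t^{-\delta}\mathcal D^{j+k-1}.$$
Since $\ell t^{-\delta}\le1$, Gronwall's inequality shows that $e^{is\beta}$ is bounded on each $\mathcal H^k$, uniformly in $t$ and for bounded $s$.

Let $\mathrm d$ be one of $\partial_t$, $[p^\alpha,\cdot\,]$, $[h(x),\cdot\,]$ or $D_0$. By (4.5) and Duhamel's formula, on $\bigcap_k\mathcal H^k$,
$$\mathrm dF(\beta)=\int\omega(s)\int_0^1e^{i(1-\tau)s\beta}(\mathrm d\beta)\,e^{i\tau s\beta}\,d\tau\,ds.\tag{A.3}$$
This gives the regularity required in Definition 4.2, and the bound
$$\|[h,F(\beta)]\|\le Ct^\nu\|\nabla h\|_\infty.\tag{A.4}$$

*Verification of (M2).* By (A.4), $[Z,F(\beta)]=O(t^{\nu-1-\mu})$. Split each of $V_a^{\rm l}$, $\operatorname{Re}V_a^{\rm s}$, $W_a$ and $W_a^{1/2}$ by a smooth cutoff into a part supported in $|x^a|\le\kappa t^\delta$ and a part supported in $|x^a|\ge\kappa t^\delta/2$. The first part commutes with $F(\beta)$, by (L1).

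For $V_a^{\rm l}$, the second part has gradient $O(t^{-\delta(1+\mu)})$, and we use (A.4). For $\operatorname{Re}V_a^{\rm s}$ and $W_a$ it has norm $O(t^{-\delta\sigma})$ when $t$ is large, and for $W_a^{1/2}$ it has norm $O(t^{-\delta\sigma/2})$. Now (M2) follows from (4.2).

*Verification of (M1).* Let $P=D_0\beta=\ell D_0B+\dot\ell B-\dot\theta$. Then $[\beta,[\beta,P]]\in t^{3\nu-3\delta}\mathcal D^2$. Expand $e^{-i\tau\beta}Pe^{i\tau\beta}$ to second order and evaluate at $\tau=\pm(s_2-s_1)/2$. The linear terms cancel. For bounded $s_1,s_2$ and $s=s_1+s_2$, we get
$$\tfrac12\big(e^{is_1\beta}Pe^{is_2\beta}+e^{is_2\beta}Pe^{is_1\beta}\big)=e^{is\beta/2}Pe^{is\beta/2}+O(t^{-1-\varepsilon})$$
as operators from $\mathcal H^2$ to $\mathcal H$.

Apply this to (A.3), and to
$$f(\beta)Pf(\beta)=\iint\hat f(s_1)\hat f(s_2)\,e^{is_1\beta}Pe^{is_2\beta}\,ds_1ds_2 .$$
Both equal $\int\omega(s)e^{is\beta/2}Pe^{is\beta/2}ds$ up to an error of the same size. With (A.2), we obtain
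$$D_0F(\beta)\ge F'(\beta)(\dot\ell B-\dot\theta)-Ct^{-1-\varepsilon}\langle p\rangle^4 .$$
In case (A) the first term vanishes. In case (B) it equals $t^{-1}F'(\beta)\big(\nu\beta+(\nu-\varepsilon)t^\varepsilon\big)$. This function of $\beta$ is negative only where $\beta\le-\frac23t^\varepsilon$. There it is $O(t^{-1-\varepsilon})$, since $F'$ is a Schwartz function. ∎

*Proof of Lemma 4.6.* The function $g_M$ commutes with the potentials and is a uniformly bounded multiplier of $\mathcal H^2$. So only (M1) needs proof. Write $\bar F=\bar F(\beta)$ and $z=r/(Mt^\gamma)$. We have
$$D_0(g_M\bar Fg_M)=g_M(D_0\bar F)g_M+2\operatorname{Re}(g_M\bar F\,D_0g_M).$$
By Lemma 4.5, the first term is at most $Ct^{-1-\varepsilon}\langle p\rangle^4$. In the second, insert
$$D_0g_M=\frac1{Mt^\gamma}Bg'(z)-\frac\gamma tzg'(z)+O(t^{-2\gamma}).$$

Set $k=\sqrt{g(z)g'(z)}$. Each of the functions $h=g(z)$, $g'(z)$, $zg'(z)$, $k$, $k\sqrt z$ has gradient $O(t^{-\gamma})$. By (A.4), $[h,\bar F]=O(t^{\nu-\gamma})$. Also,
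$$[h,B\bar F]=[h,B]\bar F+B[h,\bar F]=O(t^{\nu-\gamma})$$
as an operator from $\mathcal H$ to $\mathcal H^{-1}$. Up to a form bounded by $Ct^{\nu-2\gamma}\langle p\rangle^2$, the second term therefore equals
$$\frac2{Mt^\gamma}\,k\,B\bar F\,k-\frac{2\gamma}t\,k\sqrt z\,\bar F\,k\sqrt z .$$
The last term here is non-positive. As $\lambda\bar F(\lambda)$ is bounded above,
$$B\bar F=t^{-\nu}(\beta+t^\varepsilon)\bar F(\beta)\le Ct^{\varepsilon-\nu}.$$
By (4.1) and (4.2), we conclude that $D_0(g_M\bar Fg_M)\le Ct^{-1-\varepsilon}\langle p\rangle^4$, uniformly in $M\geq1$. ∎

## Appendix B. Appendix to Section 3

*Proof of Theorem 3.4.* We guide a wave between absorbing walls. Additional channels produced by slowly decaying real potentials were found by Yafaev, see [21], and the example is in that spirit.

Write $x=(s,y)$. Let $W=s^{-\sigma}$ on the layer
$$\Sigma=\{s\ge1,\ \sqrt s\le|y|\le\sqrt s+s^{\sigma/2}\},$$
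and $W=0$ elsewhere. For $k\in[1,2]$, let $\phi_k$ be the normalized positive Dirichlet ground state of $-\frac12\partial_z^2-\frac{k^2}8z^2$ on $[-1,1]$, with eigenvalue $\lambda_k$. Extend it to $\mathbb R$ as a solution of the differential equation. It is smooth in $(k,z)$, and
$$v_k(s,y)=s^{-1/4-i\lambda_k/k}\,e^{iky^2/(4s)}\,\phi_k(y/\sqrt s)$$
solves $(ik\partial_s+\frac12\partial_y^2)v_k=0$.

Let $\zeta=\chi((|y|-\sqrt s)/s^{\sigma/2})$, where $\chi$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Fix a non-zero $\alpha\in C_c^\infty((1,2))$, and set
$$w=t^{-1/2}e^{is^2/(2t)}h,\qquad h=\big[\alpha(k)\zeta v_k\big]_{k=s/t}.$$
Then $w(t)$ is supported in $\Gamma_t$, and $\|w(t)\|\to\|\alpha\|_{L^2}>0$. Moreover,
$$(i\partial_t-H)w=t^{-1/2}e^{is^2/(2t)}\Big(\big[\alpha(k)(ik\partial_s+\tfrac12\partial_y^2)(\zeta v_k)\big]_{k=s/t}+\tfrac12\partial_s^2h+iWh\Big).$$

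On $\{|y|<\sqrt s\}$ only $\partial_s^2h$ contributes. The resulting error has norm $O(t^{-2}\log^2t)$, which is integrable.

On $\Sigma\cap\Gamma_t$, since $\phi_k(\pm1)=0$, we have
$$v_k=O(t^{-3/4+\sigma/2}),\quad\partial_yv_k=O(t^{-3/4}),\quad\partial_y^j\zeta=O(t^{-j\sigma/2}),\quad\partial_s^j\zeta=O(t^{-j(1+\sigma)/2}).$$
The $j$-th $s$-derivative of $v_{s/t}$ is $O(t^{-1/4-j}\log^jt)$. Hence the error there is $O(t^{-5/4-\sigma/2})$ pointwise, on a set of area $O(t^{1+\sigma/2})$ on which $W\ge(2t)^{-\sigma}$. It can therefore be written as $W^{1/2}g$ with
$$\|g(t)\|^2=O(t^{(\sigma-3)/2}).$$
This is integrable because $\sigma<1$.

By Lemma 4.1(d), $w$ is a limit of orbits in $\mathcal B$. Any orbit $u$ with $\|u-w\|_{\mathcal B}<\|\alpha\|_{L^2}$ has the required property. ∎

*Proof of Proposition 3.5.* Set $\mathcal S_t\rho=e^{-itH}\rho\,e^{itH^*}$ and $\mathcal J\rho=\sum_kL_k\rho L_k^*$. Then
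$$\rho(t)=\mathcal S_t\rho(0)+\int_0^t\mathcal S_{t-s}\mathcal J\rho(s)\,ds .$$
For $\rho\ge0$, Lemma 4.1(a) gives $\int_0^\infty\operatorname{tr}(\mathcal J\mathcal S_t\rho)\,dt\le\operatorname{tr}\rho$. Since the jumps lower the index, the Dyson series has at most $n$ terms. Hence $\int_0^\infty\operatorname{tr}\mathcal J\rho(s)\,ds\le n$.

By Theorem 3.1, for each $s$ the contractions $e^{itK}e^{-i(t-s)H}$ converge strongly as $t\to\infty$. So $e^{itK}(\mathcal S_{t-s}\rho')e^{-itK}$ converges in trace norm for every trace-class $\rho'$. The claim follows by dominated convergence. ∎
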